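\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{ass}{AS\hspace*{-3pt}}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\L}{\mathbb{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\ess}{\mathrm{ess}}

\begin{document}

\title{Limit theorems for random walks in dynamic random environments with $\L^2$-spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

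\begin{abstract}
Let $(X_t)_{t\ge0}$ be a random walk on $\Z^d$ whose jump rates are read from a translation invariant Markov environment with equilibrium measure $\mu$. Suppose that the environment has a spectral gap on $\L^2(\mu)$, and that the rate of a jump $z$ is at most $\bar r(z)$, where $\sum_z|z|^m\bar r(z)<\infty$. We prove that the environment seen from the walk also has a spectral gap on $\L^2(\mu)$, however strongly the walk depends on the environment. We deduce:
\begin{enumerate}[(a)]
\item the strong law of large numbers ($m=1$),
\item the annealed invariance principle and local limit theorem ($m=2$),
\item the annealed Berry-Esseen theorem ($m=3$),
\item the quenched invariance principle, for local rates of finite range, when information travels at finite speed in the environment.
\end{enumerate}
The dimension is arbitrary, and neither ellipticity nor reversibility is assumed. For general environments with a spectral gap, the annealed invariance principle was known in a perturbative regime, and the law of large numbers was known in that regime or in dimension one. As an application, we treat random walks on the East and Fredrickson-Andersen models at every density.
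\end{abstract}

\section{Introduction}

This paper deals with random walks in dynamic random environments. Let $\Omega$ be a Polish space on which $\Z^d$ ($d\ge1$) acts by homeomorphisms $\tau_x$. The basic example is $\Omega=\mathbb S^{\Z^d}$ with $(\tau_x\eta)(y)=\eta(x+y)$. The \emph{environment} is a time homogeneous Markov process $\omega=(\eta_t)_{t\ge0}$ on $\Omega$ with c\`adl\`ag paths. Its semigroup is denoted by $(P_t)_{t\ge0}$, and its law by $\bP_\alpha$ when $\eta_0\sim\alpha$. Given $\omega$, the walk starts from $X_0=0$ and, at time $t$,
\[
\text{jumps from $x$ to $x+z$ at rate } r(z,\tau_x\eta_t),
\]
where $r:\Z^d\times\Omega\to[0,\infty)$ is measurable and $r(0,\cdot)=0$. We write $P^\omega$ for the law of the walk given $\omega$ (the \emph{quenched} law) and $\P_\alpha$ for the joint law of the environment and the walk (the \emph{annealed} law). The subscript $\eta$ stands for $\alpha=\delta_\eta$. The \emph{environment seen from the walk} is the Markov process
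\[
\xi_t:=\tau_{X_t}\eta_t .
\]
Our assumptions are the following.

\begin{ass}\label{AS1}
We have $P_t(f\circ\tau_x)=(P_tf)\circ\tau_x$ for all $t$, $x$ and bounded measurable $f$. The probability measure $\mu$ on $\Omega$ is invariant under every $P_t$ and every $\tau_x$.
\end{ass}

Write $\L^p:=\L^p(\mu)$, let $\|\cdot\|_p$ be the norm of a function or of an operator on this space, and set $\Pi f:=\mu(f)1_\Omega$.

\begin{ass}\label{AS2}
There are $C_0,\gamma>0$ such that $\|P_t-\Pi\|_2\le C_0e^{-\gamma t}$ for all $t\ge0$.
\end{ass}

\begin{ass}\label{AS3}
There is a function $\bar r$ on $\Z^d$ such that $r(z,\eta)\le\bar r(z)$ for all $z,\eta$, and
\[
\sum_z(1+|z|)^m\,\bar r(z)<\infty .
\]
The order $m\in\{0,1,2,3\}$ is specified in each statement.
\end{ass}

The set of possible jumps is $\cJ:=\{z:\mu(r(z,\cdot))>0\}$.

In general $\mu$ is not invariant for $(\xi_t)$, because the walk may linger in atypical parts of the environment. This is well understood when the environment forgets its initial state \emph{uniformly} in that state \cite{BZ,DKL,DL,AHR,RV}. Uniform mixing fails for many particle systems that satisfy (AS\ref{AS2}). Kinetically constrained models, for instance, have configurations in which nothing can move.

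Two general approaches are available under (AS\ref{AS2}). Komorowski and Olla \cite{KO} and Avena, Blondel and Faggionato \cite{ABF16,ABF18} consider perturbations of a motion for which $\mu$ is invariant, the perturbation being small compared with the gap. In this regime a law of large numbers and an annealed invariance principle are proved in \cite{ABF18}. Blondel, Hil\'ario and Teixeira \cite{BHT} prove a law of large numbers with no smallness condition, under a decoupling hypothesis weaker than (AS\ref{AS2}). Their proof is for nearest-neighbour walks in dimension one, and it was extended to finite range walks on $\Z$ in \cite{All}. To our knowledge, outside the perturbative regime, the law of large numbers under (AS\ref{AS2}) has remained open for $d\ge2$, and the central limit theorem has remained open in every dimension.

We settle both questions. Under (AS\ref{AS1}-AS\ref{AS3}) with $m=0$, the process $(\xi_t)$ has an invariant probability measure equivalent to $\mu$ and a spectral gap on $\L^2$ (Theorem~\ref{gap}). The walk then satisfies:
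{\it
\begin{enumerate}[(a)]\setlength{\itemsep}{0mm}
\item the strong law of large numbers, if $m=1$;
\item the annealed invariance principle if $m=2$, with a nondegenerate covariance when $\cJ$ spans $\R^d$, and the local limit theorem when $\cJ$ generates the group $\Z^d$;
\item the Berry-Esseen theorem with rate $t^{-1/2}$, if $m=3$;
\item the quenched invariance principle, under the locality condition (AS\ref{AS4}) of Section~\ref{S-quenched}.
\end{enumerate}}
\noindent The orders $m$ and the conditions on $\cJ$ are the classical ones for a walk whose rates do not depend on the environment.

The proofs have three ingredients.
\begin{itemize}\setlength{\itemsep}{0mm}
\item The pair $(\xi_t,X_t)$ is a Markov additive process. Ferr\'e, Herv\'e and Ledoux \cite{FHL} show that an $\L^2$-spectral gap of the driving process gives the classical limit theorems for the additive component. They do this by combining the semigroup property of the Fourier operators with the Nagaev-Guivarc'h method, and we follow their scheme for (a)-(c). Their theorems take the invariant measure and the gap of the driving process as data. Here neither is known in advance.
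\item The new step supplies these data. The positions that the walk can reach by time $t$ are subexponentially many, whereas the environment relaxes exponentially fast. Summing over these positions, we dominate every Fourier operator by a kernel that is exponentially close to an operator of rank one. Lemma~\ref{essential} turns this domination into quasi-compactness. The comparison of volume growth with relaxation also underlies \cite{RV}, where it is carried out in the supremum norm.
\item For (d) we use the method of Bolthausen and Sznitman \cite{BS}, with two walks in one environment, as in \cite{DKL}. We count their encounters by a convexity argument that needs no ellipticity.
\end{itemize}

Section~\ref{S-gap} establishes the spectral gap. Section~\ref{S-clt} contains the law of large numbers and the annealed invariance principle, and Section~\ref{S-ref} their refinements. The quenched theorem is proved in Section~\ref{S-quenched}, and kinetically constrained models are treated in Section~\ref{S-kcm}. Conditions (AS\ref{AS1}-AS\ref{AS2}), and (AS\ref{AS3}) with $m=0$, are in force throughout. The letters $C,c$ denote positive constants whose values may change.

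\section{The spectral gap of the environment seen from the walk}\label{S-gap}

\subsection{Basic facts. Fourier operators}

Set $\Lambda:=\sum_z\bar r(z)$. Take a Poisson point process on $(0,\infty)\times\Z^d\times[0,1]$ with intensity $dt\otimes\bar r\otimes du$, independent of $\omega$. Its points $(t,z,u)$ are called \emph{proposals}. A walk located at $x$ just before time $t$ makes the jump $z$ if $u\,\bar r(z)<r(z,\tau_x\eta_t)$, and stays at $x$ otherwise. This constructs $(X_t)$. Let $\cF_t$ be generated by the environment and the proposals up to time $t$. The construction and (AS\ref{AS1}) give the following facts.
\begin{enumerate}[(F1)]\setlength{\itemsep}{0mm}
\item Given $\cF_s$, the process $(\xi_{s+t},X_{s+t}-X_s)_{t\ge0}$ has the law of $(\xi_t,X_t)_{t\ge0}$ under $\P_{\xi_s}$. This is the Markov additive property.
\item The event that there is no proposal in $(0,t]$ is independent of $\omega$ and has probability $e^{-\Lambda t}$. On this event, $X_t=0$ and $\xi_t=\eta_t$.
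\item $\P_\mu(X_1=z)\ge e^{-\Lambda}\mu(r(z,\cdot))$, as one sees by considering a single proposal.
\item Let $O_n$ be the sum of the lengths of the jumps proposed in $(n,n+1]$. Then $|X_t-X_n|\le O_n$ for $t\in[n,n+1]$. The $O_n$ are i.i.d., are independent of $\omega$, and have a finite moment of order $m$.
\end{enumerate}

As in \cite{FHL}, define the Fourier operators by
\[
S_t(\zeta)f(\eta):=\E_\eta\big[e^{i\langle\zeta,X_t\rangle}f(\xi_t)\big],\qquad\zeta\in\R^d .
\]
Then $Q_t:=S_t(0)$ is the semigroup of $(\xi_t)$.

\begin{pro}\label{fourier}
We have $S_{t+s}(\zeta)=S_t(\zeta)S_s(\zeta)$, and $\|S_t(\zeta)\|_p\le e^{\Lambda t}$ for $1\le p\le\infty$. Under (AS\ref{AS3}) of order $m$, the map $\zeta\mapsto S_t(\zeta)$ is of class $\mathcal C^m$ for the operator norm on $\L^2$, with derivatives bounded uniformly in $\zeta\in\R^d$ and $t\in[0,1]$.
\end{pro}

\begin{proof}
The semigroup property follows from (F1). Put
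\[
J(\zeta)f:=\sum_z r(z,\cdot)\,e^{i\langle\zeta,z\rangle}f\circ\tau_z+\Big(\Lambda-\sum_zr(z,\cdot)\Big)f .
\]
Conditioning on the times of the proposals gives
\begin{equation}\label{dyson}
S_t(\zeta)=e^{-\Lambda t}\sum_{k\ge0}\int_{0<t_1<\dots<t_k<t}P_{t_1}J(\zeta)P_{t_2-t_1}\cdots J(\zeta)P_{t-t_k}\,dt_1\cdots dt_k ,
\end{equation}
where the integral for $k=0$ means $P_t$. The $P_s$ are contractions on $\L^p$ and $\|J(\zeta)\|_p\le2\Lambda$, which proves the norm bound. By (AS\ref{AS3}), $J(\cdot)$ is $\mathcal C^m$ with bounded derivatives. For $t\le1$, the derivatives of order at most $m$ of the $k$-th term are therefore bounded by $(k+1)^mC^k/k!$.
\end{proof}

\subsection{A dominating kernel}

Let $A_t\subset\Z^d$ be the set of the sums of all subfamilies of the jumps proposed in $(0,t]$. This random set does not depend on $\omega$. Let $w_t(x)$ be the probability that $x\in A_t$, and define
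\[
W_t:=\sum_xw_t(x),\qquad K_tf:=\sum_xw_t(x)\,P_t(f\circ\tau_x).
\]
For a complex kernel $S$ and a positive kernel $K$, the notation $|S|\le K$ means that the total variation measure of $S(\eta,\cdot)$ is at most $K(\eta,\cdot)$ for every $\eta$.

\begin{lem}\label{domination}
We have $|S_t(\zeta)|\le Q_t\le K_t$ and, for $1\le p\le\infty$,
\begin{equation}\label{Kt}
\|K_t\|_p\le W_t,\qquad\|K_t-W_t\Pi\|_p\le W_t\,\|P_t-\Pi\|_p .
\end{equation}
Moreover $1\le W_t<\infty$ and $\lim_{t\to\infty}t^{-1}\log W_t=0$.
\end{lem}

\begin{proof}
Since $X_t\in A_t$, we have $P^\omega(X_t=x)\le w_t(x)$ for every $\omega$. Hence, for $f\ge0$,
\[
Q_tf(\eta)=\int\sum_xP^\omega(X_t=x)\,f(\tau_x\eta_t)\,\bP_\eta(d\omega)\le K_tf(\eta).
\]
The inequality $|S_t(\zeta)|\le Q_t$ is clear. The bounds \eqref{Kt} hold because each $\tau_x$ preserves $\mu$.

Given $\varepsilon>0$, choose an integer $R$ with $\sum_{|z|>R}\bar r(z)\le\varepsilon$. Let $N$ and $N'$ count the proposals in $(0,t]$ with $|z|\le R$ and $|z|>R$ respectively. They are independent Poisson variables, with means at most $\Lambda t$ and $\varepsilon t$. The set $A_t$ has at most $2^{N'}(2RN+1)^d$ points, and $W_t$ is its expected cardinality. Thus $W_t\le C_R\,e^{\varepsilon t}(1+t)^d$.
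\end{proof}

Let $Q_t^*$ be the adjoint of $Q_t$ with respect to $\mu$. It maps the density of $\xi_0$ to that of $\xi_t$, so it is a positive contraction of $\L^1$.

\begin{lem}\label{bounded}
For $1<p<\infty$ we have $\sup_t\|Q_t^*\|_p<\infty$. In particular $\sup_{t,\zeta}\|S_t(\zeta)\|_2<\infty$.
\end{lem}

\begin{proof}
The norm of $P_t-\Pi$ is at most $2$ on $\L^1$ and on $\L^\infty$. By (AS\ref{AS2}) and the Riesz-Thorin theorem, it decays exponentially on $\L^{p/(p-1)}$. Lemma~\ref{domination} then provides $s>0$ with $\|K_s^*-W_s\Pi\|_p\le1/2$. As $|Q_s^*g|\le K_s^*|g|$, we obtain
\[
\|Q_s^*g\|_p\le\tfrac12\|g\|_p+W_s\|g\|_1 .
\]
By iteration, $\|Q_{ns}^*g\|_p\le2^{-n}\|g\|_p+2W_s\|g\|_1$. Proposition~\ref{fourier} takes care of the intermediate times. The last assertion follows from $|S_t(\zeta)|\le Q_t$.
\end{proof}

\subsection{Quasi-compactness}

The last displayed inequality is of Doeblin-Fortet type. The usual criterion for quasi-compactness does not apply to it, because the unit ball of $\L^p$ is not compact in $\L^1$. We use the next lemma instead. Write $(f,g):=\mu(f\bar g)$, and let $\|S\|_{\ess}$ be the distance from an operator $S$ on $\L^2$ to the compact operators.

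\begin{lem}\label{essential}
Let $K$ be a positive kernel acting on $\L^2$, with $\|K\|_2\le W$ and $\|K-W\Pi\|_2\le\varepsilon$. Every complex kernel $S$ with $|S|\le K$ satisfies $\|S\|_{\ess}\le\sqrt{W\varepsilon}$.
\end{lem}

\begin{proof}
Let $(f_i)_{i\le k}$ and $(g_i)_{i\le k}$ be two orthonormal families in $\L^2$. We first show that
\begin{equation}\label{kyfan}
\Big|\sum_{i=1}^k(Sf_i,g_i)\Big|^2\le Wk\,(W+\varepsilon k).
\end{equation}
Set $F:=(\sum_i|f_i|^2)^{1/2}$ and $G:=(\sum_i|g_i|^2)^{1/2}$, so that $\|F\|_2^2=\|G\|_2^2=k$. Set also
\[
\theta(\eta,\eta'):=\sum_if_i(\eta')\overline{g_i(\eta)},\qquad\varpi(d\eta,d\eta'):=\mu(d\eta)K(\eta,d\eta').
\]
The left side of \eqref{kyfan} is at most $(\int|\theta|\,d\varpi)^2$. With the convention $0/0=0$, the Cauchy-Schwarz inequality bounds this by
\begin{equation}\label{CS}
\int F(\eta')G(\eta)\,d\varpi\ \times\ \int\frac{|\theta(\eta,\eta')|^2}{F(\eta')G(\eta)}\,d\varpi .
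\end{equation}
The first factor is $(KF,G)\le Wk$. The second factor equals $\sum_{i,j}(KU_{ij},V_{ij})$, where
\[
U_{ij}:=f_i\bar f_j/F,\qquad V_{ij}:=g_i\bar g_j/G .
\]
We have $\sum_{i,j}\|U_{ij}\|_2^2=\mu(F^2)=k$. On the other hand, Bessel's inequality gives
\[
\sum_{i,j}|\mu(U_{ij})|^2=\sum_j\sum_i|(f_i,f_j/F)|^2\le\sum_j\|f_j/F\|_2^2\le1 .
\]
The same two bounds hold for $(V_{ij})$. Writing $K=W\Pi+(K-W\Pi)$, we see that the second factor in \eqref{CS} is at most $W+\varepsilon k$. This proves \eqref{kyfan}.

Let $S=OH$ be the polar decomposition of $S$, with $H=(S^*S)^{1/2}$. Fix $a>\sqrt{W\varepsilon}$, and let $E$ be the spectral projection of $H$ on $(a,\infty)$. If $f_1,\dots,f_k$ are orthonormal in the range of $E$, then the $g_i:=Of_i$ are orthonormal and $(Sf_i,g_i)=(Hf_i,f_i)\ge a$. By \eqref{kyfan}, $k\le W^2/(a^2-W\varepsilon)$. Thus $SE$ has finite rank, while $\|S-SE\|_2\le a$.
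\end{proof}

\begin{rem}
That compactness passes to dominated positive operators goes back to Dodds and Fremlin \cite{DF}. Quasi-compactness of dominated operators is studied in \cite{MM}, and a related criterion for reversible Markov operators is due to Miclo \cite{Mic}. We need a quantitative statement, because the norm of $K_t$ grows with $t$. The normalised tensor squares $(U_{ij})$ are borrowed from the comparison of local and global correlations on graphs, see \cite{BRS}.
\end{rem}

\begin{pro}\label{qc}
For every $\zeta\in\R^d$, the operator $S_1(\zeta)$ on $\L^2$ has spectral radius at most $1$ and essential spectral radius at most $e^{-\gamma/2}$. Its spectral values of modulus larger than $e^{-\gamma/2}$ are therefore isolated eigenvalues of finite algebraic multiplicity.
\end{pro}

\begin{proof}
The first bound follows from Lemma~\ref{bounded}. By the semigroup property and Lemmas~\ref{domination} and~\ref{essential},
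\[
\|S_1(\zeta)^n\|_{\ess}\le W_n\sqrt{C_0}\,e^{-\gamma n/2}.
\]
The essential spectral radius is the limit of the $n$-th root of the left side \cite{Nus}, and $W_n^{1/n}\to1$.
\end{proof}

\subsection{The invariant measure and the peripheral spectrum}

\begin{lem}\label{density}
There is a probability measure $\nu=h\mu$ that is invariant under every $Q_t$, with $h>0$ a.e.\ and $h\in\L^p$ for all $p<\infty$.
\end{lem}

\begin{proof}
By Lemma~\ref{bounded}, the probability densities $h_T:=T^{-1}\int_0^TQ_s^*1_\Omega\,ds$ are bounded in each $\L^p$, $p<\infty$, and $\|Q_t^*h_T-h_T\|_2\le Ct/T$. Any weak limit point $h$ in $\L^2$ is an invariant probability density that lies in all these spaces. By (F2), $Q_t\ge e^{-\Lambda t}P_t$. For $B:=\{h=0\}$ we get $\nu(P_t1_B)\le e^{\Lambda t}\nu(B)=0$. Letting $t\to\infty$ and using (AS\ref{AS2}), we find $\mu(B)=0$.
\end{proof}

In particular $\P_\mu$ and $\P_\nu$ are equivalent. Below, ``a.s.'' refers to either of them.

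\begin{lem}\label{peripheral}
Suppose that $S_1(\zeta)f=\lambda f$ with $|\lambda|=1$ and $f\in\L^2\setminus\{0\}$. Then $f$ is constant, $\lambda=1$, and $\langle\zeta,z\rangle\in2\pi\Z$ for all $z\in\cJ$.
\end{lem}

\begin{proof}
Put $g:=|f|$. Then $g\le Q_1g$, and both sides have the same finite integral against $\nu$. Hence $Q_1g=g$ a.e. For $a>0$, the function $g_a:=\min(g,a)$ satisfies $Q_1g_a\le g_a$, so $Q_1g_a=g_a$ for the same reason. It follows that
\[
\E_\nu\big[(g_a(\xi_1)-g_a(\xi_0))^2\big]=2\nu(g_a^2)-2\nu(g_aQ_1g_a)=0 .
\]
Thus $g(\xi_1)=g(\xi_0)$ a.s. By (F2), $g(\eta_1)=g(\eta_0)$ a.s. So $P_1g=g$, and $g$ is constant by (AS\ref{AS2}).

We may now assume that $|f|=1$. The variable $e^{i\langle\zeta,X_1\rangle}f(\xi_1)$ has modulus one, and so has its conditional mean $\lambda f(\xi_0)$ given $\xi_0$. Therefore
\[
e^{i\langle\zeta,X_1\rangle}f(\xi_1)=\lambda f(\xi_0)\quad\text{a.s.}
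\]
By (F2) again, $P_1f=\lambda f$. Condition (AS\ref{AS2}) forces $f$ to be constant and $\lambda=1$. Then $e^{i\langle\zeta,X_1\rangle}=1$ a.s., and (F3) gives the last assertion.
\end{proof}

\begin{thm}[Spectral gap]\label{gap}
Assume (AS\ref{AS1}-AS\ref{AS3}) with $m=0$. The measure $\nu$ of Lemma~\ref{density} is the only invariant probability measure of $(\xi_t)$ that is absolutely continuous with respect to $\mu$. For each $p\in[2,\infty)$ there are $C,c>0$ such that
\begin{equation}\label{eq-gap}
\forall t\ge0,\ \forall f\in\L^p,\qquad\|Q_tf-\nu(f)\|_p\le Ce^{-ct}\|f\|_p .
\end{equation}
\end{thm}

\begin{proof}
By Proposition~\ref{qc} and Lemma~\ref{peripheral}, the only spectral value of $Q_1$ on the unit circle is the isolated eigenvalue $1$, and its eigenfunctions are the constants. There is no Jordan block, since the powers of $Q_1$ are bounded. Hence $Q_1^n$ converges exponentially fast, in operator norm on $\L^2$, to a projection onto the constants. As $\nu$ is an invariant continuous linear form on $\L^2$, this projection is $f\mapsto\nu(f)1_\Omega$. With Proposition~\ref{fourier}, this proves \eqref{eq-gap} for $p=2$. Interpolation with $\L^\infty$ gives the other values of $p$. Finally, if $\nu'\ll\mu$ is invariant and $f$ is bounded, then $\nu'(f)=\nu'(Q_tf)\to\nu(f)$.
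\end{proof}

\begin{rem}
In \cite{ABF18} the invariant density is obtained by summing a Dyson-Phillips series, and the smallness condition serves to control that series for large times. We use the series \eqref{dyson} only on bounded time intervals. The price is that our constant $c$ is not explicit.
\end{rem}

\section{The law of large numbers and the central limit theorem}\label{S-clt}

An initial law $\alpha$ is called \emph{admissible} if it has a density in $\L^2$ with respect to $\mu$. Both $\mu$ and $\nu$ are admissible.

Under $\P_\nu$, the sequence $(\xi_n,X_{n+1}-X_n)_{n\ge0}$ is stationary. It is also mixing, by the covariance computation of \cite[Section~3]{FHL}. Indeed, let $F$ be bounded and $\cF_k$-measurable. Let $G_n$ be a fixed bounded function of the sequence shifted by $n\ge k$, and put $g(\eta):=\E_\eta[G_0]$. By (F1) and \eqref{eq-gap},
\[
\E_\nu[FG_n]=\E_\nu\big[F\,Q_{n-k}g(\xi_k)\big]\longrightarrow\E_\nu[F]\,\E_\nu[G_0].
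\]

\begin{thm}\label{lln}
Under (AS\ref{AS1}-AS\ref{AS3}) with $m=1$, we have $\P_\mu$-a.s.
\[
\lim_{t\to\infty}\frac{X_t}{t}=v:=\sum_zz\,\nu(r(z,\cdot)).
\]
\end{thm}

\begin{proof}
The compensation formula and the invariance of $\nu$ give $\E_\nu[X_t]=tv$. The ergodic theorem gives the limit along the integers, and (F4) extends it to real times.
\end{proof}

The function $b(\eta):=\E_\eta[X_1]-v$ is bounded and $\nu(b)=0$. By Theorem~\ref{gap}, the series
\[
\chi:=\sum_{n\ge0}Q_nb
\]
converges in every $\L^p$ with $p<\infty$. Since $h\in\L^2$, the function $\chi$ also has all moments under $\nu$. We fix a finite Borel version of it. From $\chi-Q_1\chi=b$ and (F1), we see that
\begin{equation}\label{mart}
M_n:=X_n-nv+\chi(\xi_n)-\chi(\xi_0)
\end{equation}
is a martingale under $\P_\nu$, with stationary ergodic increments. This is the decomposition of Gordin and Lif\v sic \cite{GL}. For $m=2$, put
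\[
\Sigma:=\E_\nu[M_1M_1^*],\qquad B^\lambda(t):=\frac{X_{\lambda t}-\lambda tv}{\sqrt\lambda}\quad(0\le t\le1),
\]
where the star denotes transposition. Let $B$ be a centered Brownian motion on $[0,1]$ with covariance matrix $\Sigma$.

\begin{thm}\label{clt}
Assume (AS\ref{AS1}-AS\ref{AS3}) with $m=2$, and let $\alpha$ be admissible. Under $\P_\alpha$, the process $B^\lambda$ converges in distribution to $B$ in the Skorokhod space as $\lambda\to\infty$. Moreover $\langle\zeta,\Sigma\zeta\rangle>0$ unless $\zeta$ is orthogonal to $\cJ$.
\end{thm}

\begin{proof}
Under $\P_\nu$, the invariance principle for martingales with stationary, ergodic, square integrable increments \cite[Section~18]{Bil} applies to $(M_n)$. The variables $\chi(\xi_k)$ are identically distributed and square integrable, and so are the $O_k$. Hence $\max_{k\le n}(|\chi(\xi_k)|+O_k)/\sqrt n\to0$ in probability. This proves the convergence for $\alpha=\nu$.

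Let $\alpha$ be admissible and fix $s>0$. By (F1) and \eqref{eq-gap}, the law of $(X_{s+t}-X_s)_{t\ge0}$ under $\P_\alpha$ is within $Ce^{-cs}$ in total variation of the law of $X$ under $\P_\nu$. By (F4), replacing $X$ with this shifted process changes $B^\lambda$ by a term whose supremum tends to $0$ in probability. Let $\lambda\to\infty$, then $s\to\infty$.

If $\langle\zeta,\Sigma\zeta\rangle=0$, then $\langle\zeta,M_1\rangle=0$ a.s. For every real $u$, the function $e^{iu\langle\zeta,\chi\rangle}$ is then an eigenfunction of $S_1(u\zeta)$ with eigenvalue $e^{iu\langle\zeta,v\rangle}$. Lemma~\ref{peripheral} gives $u\langle\zeta,z\rangle\in2\pi\Z$ for all $u$ and all $z\in\cJ$. So $\zeta$ is orthogonal to $\cJ$.
\end{proof}

\section{Refinements of the central limit theorem}\label{S-ref}

\subsection{Expansion of the characteristic function}

The next statement is the counterpart of \cite[Propositions~4.2--4.4]{FHL}. Our Fourier operators are smooth on the single space $\L^2$, so ordinary perturbation theory, as in \cite{HH}, is enough.

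\begin{pro}\label{expansion}
Let $m\in\{2,3\}$, let $\alpha$ be admissible and let $f\in\L^2$. There are a ball $\cO$ centered at $0$ and $\kappa\in(0,1)$ such that, for $t\ge1$ and $\zeta\in\cO$,
\begin{equation}\label{eq-exp}
\E_\alpha\big[e^{i\langle\zeta,X_t\rangle}f(\xi_t)\big]=e^{t\psi(\zeta)}L_t(\zeta)+R_t(\zeta).
\end{equation}
The functions $\psi$, $L_t$, $R_t$ are of class $\mathcal C^m$ on $\cO$, and $\psi$ does not depend on $\alpha$ or $f$. The derivatives of order $0,\dots,m$ of $L_t$ and of $\kappa^{-t}R_t$ are bounded uniformly in $t$ and $\zeta$. We have $L_t(0)=\nu(f)$, and $R_t(0)=0$ if $f=1_\Omega$. Finally,
\[
\psi(0)=0,\qquad\nabla\psi(0)=iv,\qquad\mathrm{Hess}\,\psi(0)=-\Sigma .
\]
\end{pro}

\begin{proof}
By Theorem~\ref{gap}, there is $\kappa<1$ such that the spectrum of $Q_1$, apart from the simple eigenvalue $1$, lies in the open disc of radius $\kappa$. Let $\Gamma_0$ be the boundary of this disc and $\Gamma_1$ a small circle around $1$. By Proposition~\ref{fourier}, for $\zeta$ in a small ball $\cO$ the resolvent $(w-S_1(\zeta))^{-1}$ exists for all $w$ on or outside these circles. On the circles it is $\mathcal C^m$ in $\zeta$ with bounded derivatives. The Riesz projection $\Pi(\zeta)$ associated with $\Gamma_1$ is thus $\mathcal C^m$ and has rank one. The corresponding eigenvalue is $\nu(S_1(\zeta)\Pi(\zeta)1_\Omega)/\nu(\Pi(\zeta)1_\Omega)$, which we write as $e^{\psi(\zeta)}$ with $\psi(0)=0$.

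Let $t=n+s$ with $n$ an integer and $0\le s<1$. The left side of \eqref{eq-exp} is $\alpha(S_1(\zeta)^nS_s(\zeta)f)$. So \eqref{eq-exp} holds with
\begin{align*}
L_t(\zeta)&:=e^{-s\psi(\zeta)}\,\alpha\big(\Pi(\zeta)S_s(\zeta)f\big),\\
R_t(\zeta)&:=\frac1{2i\pi}\oint_{\Gamma_0}w^n\,\alpha\big((w-S_1(\zeta))^{-1}S_s(\zeta)f\big)\,dw .
\end{align*}
The bounds and the values at $0$ follow from these formulas.

Now take $\alpha=\nu$ and $f=1_\Omega$. Differentiating \eqref{eq-exp} at $0$ gives $itv=t\nabla\psi(0)+O(1)$. Multiplying \eqref{eq-exp} by $e^{-it\langle\zeta,v\rangle}$ and differentiating twice gives
\[
-\E_\nu\big[(X_t-tv)(X_t-tv)^*\big]=t\,\mathrm{Hess}\,\psi(0)+O(1).
\]
By \eqref{mart}, the left side is $-t\Sigma+O(\sqrt t)$ for integer $t$.
\end{proof}

\subsection{A local limit theorem}

When $\Sigma$ is positive definite, let $g_\Sigma$ be the density of $\cN(0,\Sigma)$.

\begin{thm}\label{llt}
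Assume (AS\ref{AS1}-AS\ref{AS3}) with $m=2$, and suppose that $\cJ$ generates the group $\Z^d$. For every admissible $\alpha$ and every $f\in\L^2$,
\[
\lim_{t\to\infty}\ \sup_{x\in\Z^d}\Big|\,t^{d/2}\,\E_\alpha\big[f(\xi_t)1_{\{X_t=x\}}\big]-\nu(f)\,g_\Sigma\Big(\frac{x-tv}{\sqrt t}\Big)\Big|=0 .
\]
If $m=3$, the supremum is $O(t^{-1/2})$.
\end{thm}

\begin{proof}
The matrix $\Sigma$ is positive definite by Theorem~\ref{clt}. Put $\psi_0(\zeta):=\psi(\zeta)-i\langle\zeta,v\rangle$, and choose $\delta>0$ such that $\mathrm{Re}\,\psi_0(\zeta)\le-c|\zeta|^2$ for $|\zeta|\le\delta$.

Let $\zeta\in[-\pi,\pi]^d$ with $|\zeta|\ge\delta$. By Proposition~\ref{qc} and Lemma~\ref{peripheral}, the spectral radius of $S_1(\zeta)$ is less than $1$. So $\|S_n(\zeta)\|_2<1/2$ for some $n$, and this inequality persists near $\zeta$. By compactness, $\|S_t(\zeta)\|_2\le Ce^{-ct}$ uniformly in such $\zeta$.

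By Fourier inversion and \eqref{eq-exp}, the supremum in the theorem is therefore at most
\[
Ce^{-ct}+\int_{|u|\le\delta\sqrt t}|\mathcal E_t(u)|\,du,\qquad
\mathcal E_t(u):=e^{t\psi_0(u/\sqrt t)}L_t(u/\sqrt t)-\nu(f)e^{-\langle u,\Sigma u\rangle/2}.
\]
The integrand tends to $0$ pointwise and is bounded by $Ce^{-c|u|^2}$. This proves the first assertion. If $m=3$, then $\psi_0(\zeta)=-\langle\zeta,\Sigma\zeta\rangle/2+O(|\zeta|^3)$. Using $|e^a-e^{a'}|\le|a-a'|\max(|e^a|,|e^{a'}|)$, we get
\begin{equation}\label{eq-rate}
|\mathcal E_t(u)|\le Ct^{-1/2}(|u|+|u|^3)\,e^{-c|u|^2}\qquad(|u|\le\delta\sqrt t),
\end{equation}
which proves the second assertion.
\end{proof}

\subsection{Rate of convergence}

\begin{thm}\label{be}
Assume (AS\ref{AS1}-AS\ref{AS3}) with $m=3$. Let $\alpha$ be admissible, let $\theta\in\R^d$ be a vector that is not orthogonal to $\cJ$, and set $\sigma^2:=\langle\theta,\Sigma\theta\rangle$. With $\Phi$ the distribution function of $\cN(0,1)$,
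\[
\forall t\ge1,\qquad\sup_{a\in\R}\Big|\,\P_\alpha\Big\{\frac{\langle\theta,X_t-tv\rangle}{\sigma\sqrt t}\le a\Big\}-\Phi(a)\Big|\le\frac C{\sqrt t}.
\]
\end{thm}

\begin{proof}
Take $f=1_\Omega$. Since $\sigma>0$, the derivation of \eqref{eq-rate} is valid for $u$ on the line $\R\theta$. Also $|R_t(\zeta)|\le C\kappa^t|\zeta|$, because $R_t(0)=0$. Let $\varphi_t$ be the characteristic function of the normalised variable in the statement. For some $\delta>0$ we obtain
\[
\int_{|s|\le\delta\sqrt t}\frac{|\varphi_t(s)-e^{-s^2/2}|}{|s|}\,ds\le\frac C{\sqrt t}+C\kappa^t .
\]
Esseen's smoothing inequality \cite[XVI.3]{Fel} completes the proof.
\end{proof}

\subsection{Regularity of the velocity}

\begin{pro}\label{analytic}
Let $I$ be an interval, and let $r_\varepsilon=r_0+\varepsilon\hat r$, $\varepsilon\in I$, be jump rates satisfying (AS\ref{AS3}) with $m=1$ and a common $\bar r$. The velocity $v(\varepsilon)$ is real analytic on $I$.
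\end{pro}

\begin{proof}
The operator $J(0)$ is affine in $\varepsilon$, so \eqref{dyson} extends $Q_1$ to an entire function of $\varepsilon$. At each $\varepsilon_0\in I$, the eigenvalue $1$ is simple and isolated. The associated Riesz projection is holomorphic and of rank one near $\varepsilon_0$, and for $\varepsilon\in I$ it is $f\mapsto\nu_\varepsilon(f)1_\Omega$. Hence $v(\varepsilon)=\nu_\varepsilon(\sum_zz\,r_\varepsilon(z,\cdot))$ is analytic near $\varepsilon_0$.
\end{proof}

\section{The quenched invariance principle}\label{S-quenched}

A quenched theorem requires some decorrelation in space. To see this, let all the spins of a configuration in $\{-1,1\}^{\Z}$ flip simultaneously at rate one, and let $\mu$ be uniform on the two constant configurations. Then (AS\ref{AS1}-AS\ref{AS2}) hold. But a walk with local drift $\eta(0)$ has quenched mean $\int_0^t\eta_s(0)\,ds$, which fluctuates on the scale $\sqrt t$. The following condition excludes such examples.

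\begin{ass}\label{AS4}
We have $\Omega=\mathbb S^{\Z^d}$ with the usual shifts, and:
\begin{enumerate}[(i)]\setlength{\itemsep}{0mm}
\item for some $R\ge1$, $\bar r(z)=0$ when $|z|>R$, and $r(z,\eta)$ depends only on $(\eta(x))_{|x|\le R}$;
\item there are $C,a_1,a_2>0$ such that, for all $\ell\ge1$, $y\ne0$ and $\eta\in\Omega$,
\[
|\Cov_{\bP_\eta}(F,G)|\le C\ell^{a_1}|y|^{-a_2}
\]
whenever $F$ and $G$ take values in $[-1,1]$, $F$ is a measurable function of $(\eta_s(x))_{s\le\ell,\,|x|\le\ell}$, and $G$ is a measurable function of $(\eta_s(x))_{s\le\ell,\,|x-y|\le\ell}$.
\end{enumerate}
\end{ass}

\begin{thm}\label{quenched}
Assume (AS\ref{AS1}-AS\ref{AS4}). For $\bP_\mu$-almost every $\omega$, the process $B^\lambda$ converges in distribution to $B$ under $P^\omega$ as $\lambda\to\infty$.
\end{thm}

If $\cJ$ is empty, the walk a.s.\ never moves, so we assume $\cJ\ne\emptyset$. We may replace $\bP_\mu$ by the equivalent measure $\bP_\nu$. Let $\omega\sim\bP_\nu$, and let $X$ and $X'$ be two walks started from $0$ in $\omega$, driven by independent families of proposals. In this section $\P$ is their joint law, $\cF_t$ includes both families, and primes refer to the second walk. Both $(M_n)$ and $(M'_n)$ are $(\cF_n)$-martingales, and each has stationary increments with all moments. By Burkholder's inequality,
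\begin{equation}\label{burk}
\E\Big[\max_{l\le n}|M_{k+l}-M_k|^4\Big]\le Cn^2 .
\end{equation}

\subsection{Two walks in the same environment}

\begin{lem}\label{encounters}
For $n\ge1$, we have $\sum_{k<n}\P\{|X_k-X'_k|\le n^{1/4}\}\le Cn^{3/4}$.
\end{lem}

\begin{proof}
Consider the martingale
\[
Z_k:=M_k-M'_k=X_k-X'_k+\chi(\xi_k)-\chi(\xi'_k).
\]
Put $\rho(x):=\min(|x|^2,1)$, and let $V(\eta)\in[0,1]$ be the expectation of $\rho(Z_1)$ when $\eta_0=\eta$.

We first check that $\nu(V)>0$. Otherwise $X_1+\chi(\xi_1)=X'_1+\chi(\xi'_1)$ a.s. The event that the second walk has no proposal in $(0,1]$ is independent of $(\omega,X)$. Therefore
\[
X_1+\chi(\xi_1)=\chi(\eta_1)\quad\text{a.s.}
\]
Taking conditional expectations given $\eta_0$, we get $v+\chi=P_1\chi$ a.e. Integration against $\mu$ gives $v=0$, and then $\chi$ is constant by (AS\ref{AS2}). So $X_1=0$ a.s., which contradicts (F3).

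Next we show that
\begin{equation}\label{lower}
\E\big[\rho(Z_{k+1}-Z_k)\mid\cF_k\big]\ge V(\xi_k)/4 .
\end{equation}
Start a third walk from $X_k$ at time $k$, with its own proposals. Let $\Delta,\Delta',\Delta''$ be the increments of \eqref{mart} on $[k,k+1]$ for the three walks. Given $\cF_k$, the pairs $(\Delta,\Delta')$ and $(\Delta'',\Delta')$ have the same law, and $\rho(\Delta-\Delta'')$ has mean $V(\xi_k)$. Since $\rho(\Delta-\Delta'')\le2\rho(\Delta-\Delta')+2\rho(\Delta''-\Delta')$, we obtain \eqref{lower}.

Let $L:=n^{1/4}$ and $\phi(x):=(L^2+|x|^2)^{1/2}$. This function is convex, and its Hessian is at least $c/L$ on $\{|x|\le3L\}$. Hence, for all $x,y\in\R^d$,
\[
\phi(x+y)-\phi(x)-\langle\nabla\phi(x),y\rangle\ge\frac cL\,\rho(y)\,1_{\{|x|\le2L\}} .
\]
For $|y|\le1$ this is Taylor's formula, and it extends to $|y|>1$ because the left side increases along rays in $y$. Apply this with $x=Z_k$ and $y=Z_{k+1}-Z_k$, take expectations and sum. By \eqref{lower} and \eqref{burk},
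\begin{equation}\label{tanaka}
\sum_{k<2n}\E\big[V(\xi_k)1_{\{|Z_k|\le2L\}}\big]\le CL\,\E\big[\phi(Z_{2n})-\phi(0)\big]\le CL\,\E|Z_{2n}|\le Cn^{3/4}.
\end{equation}

It remains to remove the weight $V$. Let $E_k:=\{|X_k-X'_k|\le L\}\in\cF_k$ and $s:=\lceil n^{1/8}\rceil$. By (F1) and \eqref{eq-gap},
\[
\nu(V)\,\P(E_k)\le\E\big[V(\xi_{k+s})1_{E_k}\big]+Ce^{-cs}.
\]
On $E_k$ we have $|Z_{k+s}|\le2L$, unless $|\chi(\xi_k)|+|\chi(\xi'_k)|+|Z_{k+s}-Z_k|>L$. By Chebyshev's inequality, this last event has probability at most $Cs/L^2\le Cn^{-3/8}$. Summing over $k<n$ and using \eqref{tanaka} proves the lemma.
\end{proof}

For an integer $T\ge1$, define the block increments
\[
\Delta_k:=M_{(k+1)T}-M_{kT},\qquad D_k:=(\Delta_k,\Delta'_k)\in\R^{2d}.
\]
Let $\Sigma_2$ be the block diagonal matrix with two blocks equal to $\Sigma$.

\begin{lem}\label{bracket}
Let $\varepsilon:=\min\{1/10,\ a_2/(8+8a_1)\}$. If $T$ divides $n$ and $T\le n^\varepsilon$, then
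\[
\frac1n\sum_{k<n/T}\E\Big|\,\E[D_kD_k^*\mid\cF_{kT}]-T\Sigma_2\Big|\le\frac C{\sqrt T}.
\]
\end{lem}

\begin{proof}
Put $\Gamma(\eta):=\E_\eta[M_1M_1^*]$. Its entries are bounded by $C(1+|\chi|^2+Q_1|\chi|^2)$, so they lie in $\L^2$. Moreover $\nu(\Gamma)=\Sigma$. By the martingale property,
\[
\E[\Delta_k\Delta_k^*\mid\cF_{kT}]-T\Sigma=\sum_{l<T}(Q_l\Gamma-\Sigma)(\xi_{kT}).
\]
By \eqref{eq-gap}, this is bounded in $\L^1(\P)$ uniformly in $k$ and $T$. The other diagonal block is treated in the same way.

The off-diagonal block is $\Cov(\Delta_k,\Delta'_k\mid\cF_{kT})$. Let $Y_k:=X_{(k+1)T}-X_{kT}$. In $\L^2(\P)$, the variable $\Delta_k-Y_k+Tv$ is bounded and $\Delta_k$ has norm $O(\sqrt T)$. So the off-diagonal block differs by $O(\sqrt T)$ in $\L^1(\P)$ from
\[
C_k:=\Cov(Y_k,Y'_k\mid\cF_{kT}).
\]
Let $F_y(\omega)$ be the quenched mean displacement during $[0,T]$ of a walk started at $y$. The two walks are independent given the environment, so
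\[
C_k=\Cov_{\bP_\eta}(F_0,F_y)\quad\text{evaluated at }\eta=\xi_{kT},\ y=X'_{kT}-X_{kT}.
\]
Since $|F_y|\le R\Lambda T$, we always have $|C_k|\le CT^2$.

Let $N$ be the number of proposals in $(0,T]$. Define $\tilde F_y$ like $F_y$, with the displacement multiplied by $1_{\{N\le T^2\}}$. Then $|\tilde F_y|\le R\Lambda T$ and $|F_y-\tilde F_y|\le R\,\E[N^3]/T^4\le C/T$. By (AS\ref{AS4})(i), $\tilde F_y$ depends only on the environment up to time $T$ within distance $\ell:=R(T^2+1)$ of $y$. If $|y|>n^{1/4}$, then (AS\ref{AS4})(ii) gives
\[
|C_k|\le C+CT^{2+2a_1}n^{-a_2/4}\le C .
\]
By Lemma~\ref{encounters}, the indices $k$ for which $|y|\le n^{1/4}$ contribute at most $CT^2n^{3/4}$ to $\sum_k\E|C_k|$. The quantity in the lemma is thus at most $CT^{-1/2}+CT^2n^{-1/4}$, and $T^{5/2}\le n^{1/4}$.
\end{proof}

\subsection{Proof of Theorem~\ref{quenched}}

By (F4), we may replace $X$ in the definition of $B^\lambda$ by its linear interpolation between integer times, and work in $\mathcal C([0,1],\R^d)$. Let $F$ be a $1$-Lipschitz function from this space to $[-1,1]$. Fix an integer $A\ge14/\varepsilon$. For an integer $j\ge2$, set $n:=j^A$ and $T:=j^{14}$. We claim that
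\begin{equation}\label{claim}
\int\big|E^\omega[F(B^n)]-\E[F(B)]\big|\,\bP_\nu(d\omega)\le Cj^{-1/4}.
\end{equation}

For $u=(u_1,\dots,u_j)\in(\R^d)^j$, let $f(u)$ be the value of $F$ at the polygonal path that starts from $0$ and has increment $u_i$ on $[(i-1)/j,i/j]$. Let $\tilde f$ be the convolution of $f$ with $\cN(0,j^{-4}\mathrm{Id})$. As $f$ is $1$-Lipschitz in each $u_i$, we have $|f-\tilde f|\le C/j$. The partial derivatives of $\tilde f$ of order $l\le3$ are bounded by $Cj^{2l}$.

Put $U_i:=(M_{in/j}-M_{(i-1)n/j})/\sqrt n$. The uniform distance between $B^n$ and the polygonal path of $U$ is at most
\[
\frac2{\sqrt n}\max_{k\le n}|\chi(\xi_k)|+\frac2{\sqrt n}\max_{i<j}\ \max_{l\le n/j}|M_{in/j+l}-M_{in/j}| .
\]
By \eqref{burk}, its norm in $\L^4(\P)$ is at most $Cn^{-1/4}+Cj^{-1/4}$. Hence $\E|F(B^n)-\tilde f(U)|\le Cj^{-1/4}$. Let $\beta_j$ be the mean of $\tilde f$ when the $u_i$ are independent with law $\cN(0,\Sigma/j)$. The same estimate for Brownian motion gives $|\E[F(B)]-\beta_j|\le Cj^{-1/4}$.

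Set $H(u,u'):=(\tilde f(u)-\beta_j)(\tilde f(u')-\beta_j)$. Its partial derivatives of order at most three are bounded by $Cj^6$. Since $U$ and $U'$ are i.i.d.\ given $\omega$,
\[
\int\big(E^\omega[\tilde f(U)]-\beta_j\big)^2\,\bP_\nu(d\omega)=\E[H(U,U')].
\]
We estimate the right side by Lindeberg's method. Each $(U_i,U'_i)$ is a sum of consecutive vectors $D_k/\sqrt n$, because $T$ divides $n/j$. Let the $G_k$ be i.i.d.\ with law $\cN(0,T\Sigma_2)$, independent of everything else. Replace $D_k$ by $G_k$ one index at a time, from the last to the first. When all have been replaced, the two arguments of $H$ are independent and the mean of $H$ is $0$.

At step $k$, expand $H$ to second order in the $k$-th vector, around $0$. The coefficients depend only on $D_0,\dots,D_{k-1}$ and on the $G_l$ with $l>k$. The first order terms have mean zero, since $\E[D_k\mid\cF_{kT}]=0$. The second order terms are controlled by Lemma~\ref{bracket}, and the remainders by \eqref{burk}. Therefore
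\[
\E[H(U,U')]\le Cj^6\Big(\frac1{\sqrt T}+\frac nT\Big(\frac Tn\Big)^{3/2}\Big)\le\frac Cj .
\]
This proves \eqref{claim}.

Now take $j=i^8$, so that $n=n_i:=i^{8A}$ and the bounds \eqref{claim} are summable in $i$. Applying them to a countable convergence determining family of functions $F$, we find that $B^{n_i}$ converges in distribution to $B$ under $P^\omega$, for almost every $\omega$. For $n_{i-1}<\lambda\le n_i$ we have $B^\lambda(t)=(n_i/\lambda)^{1/2}B^{n_i}(t\lambda/n_i)$. Since $n_i/n_{i-1}\to1$, the convergence holds as $\lambda\to\infty$. \qed

\section{Random walks on kinetically constrained models}\label{S-kcm}

Let $\Omega=\{0,1\}^{\Z^d}$ and $q\in(0,1)$. Each site carries an independent Poisson clock of rate one. When the clock at $x$ rings and a constraint at $x$ is satisfied, $\eta(x)$ is resampled: it becomes $0$ with probability $q$, and $1$ otherwise. In the \emph{East model}, $d=1$ and the constraint is $\eta(x+1)=0$. In the \emph{Fredrickson-Andersen model} with parameter $k\in\{1,\dots,d\}$, at least $k$ neighbours of $x$ must be in state $0$.

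For these models the product measure $\mu$ with $\mu\{\eta(0)=0\}=q$ is reversible. The spectral gap on $\L^2(\mu)$ is positive for every $q\in(0,1)$, by \cite{AD} for the East model and by \cite{CMRT} for the Fredrickson-Andersen models. They are not uniformly mixing, since the configuration $\eta\equiv1$ is blocked.

\begin{cor}\label{kcm}
Let the environment be one of these models, with any $q\in(0,1)$. Let the jump rates be bounded, local and of finite range, and suppose that $\cJ$ generates $\Z^d$. Then the conclusions of Theorems~\ref{gap}, \ref{lln}, \ref{clt}, \ref{llt}, \ref{be} and~\ref{quenched} hold, and $\Sigma$ is positive definite.
\end{cor}

\begin{proof}
Only (AS\ref{AS4})(ii) needs checking. Let $|y|\ge C_1\ell$, with $C_1$ large. Switch off the clocks outside the ball of radius $|y|/3$ around $0$. This can change the trajectory in $\{|x|\le\ell\}$ before time $\ell$ only if there is a nearest-neighbour path of $l:=\lfloor|y|/4\rfloor$ sites, ending in that set, whose clocks ring successively before time $\ell$. The probability of this event is at most
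\[
C\ell^d(2d\ell)^l/l!\le C\ell^de^{-c|y|}.
\]
Do the same around $y$. For a deterministic initial configuration, the two truncated systems are independent. So (AS\ref{AS4})(ii) holds with $a_1=d$ and $a_2=1$. For $|y|<C_1\ell$ it is trivial, after enlarging $C$.
\end{proof}

\begin{rem}
The walk on the East model studied in \cite{ABF16} has rates $r(\pm1,\eta)=\frac12\pm\varepsilon(2\eta(0)-1)$, with $|\varepsilon|\le\frac12$. The annealed invariance principle of \cite{ABF18} covers values of $\varepsilon$ that are small compared with the gap, and the gap vanishes faster than any power of $q$ as $q\to0$ \cite{AD}. For the remaining values, \cite{BHT} gives the law of large numbers. Corollary~\ref{kcm} shows that this walk is diffusive, annealed and quenched, for every $q$ and every $\varepsilon$, including the non-elliptic cases $\varepsilon=\pm\frac12$. By Proposition~\ref{analytic}, its velocity is analytic on $[-\frac12,\frac12]$.
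\end{rem}

\section{Conclusion}

An $\L^2$-spectral gap passes from a translation invariant environment on $\Z^d$ to the environment seen from any walk satisfying (AS\ref{AS3}). The spectral method for Markov additive processes then gives the classical limit theorems, with no perturbative condition. The proof uses the subexponential growth of $\Z^d$ in Lemma~\ref{domination}, and the possibility of standing still, (F2), takes the place of ellipticity. It also uses the gap in an essential way. It therefore says nothing about conservative environments such as the exclusion process, nor about the central limit theorem under the polynomial decoupling hypothesis of \cite{BHT}.

\end{document}
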